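\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\title{Positive Lyapunov exponent for anharmonic\\ Langevin dynamics at low friction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\NN}{{\mathbb N}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\EE}{{\bf E}}
\newcommand{\Bb}{{\cal B}}
\newcommand{\Gg}{{\cal G}}
\newcommand{\Ll}{{\cal L}}
\newcommand{\dd}{{\rm d}}
\newcommand{\dv}{{\rm div}\,}

\begin{document}

\maketitle

\begin{abstract}
Langevin dynamics in an analytic potential is shown to have a positive
Lyapunov exponent at low friction, in any dimension and at any temperature,
unless the potential is equimeasurable with a harmonic one. No integrability,
twist condition or scaling symmetry is assumed. The linearization resembles
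a band edge problem, in which Hamilton's principle replaces the Jordan block.
\end{abstract}

\section{Main results and short overview}
\label{sec-intro}

A classical particle system in contact with a heat bath is commonly described by
the Langevin equation. Its top Lyapunov exponent decides whether two nearby
trajectories driven by the same noise merge or separate. For harmonic forces
they merge. We prove that for anharmonic forces they separate once the friction
is small enough. Apart from mild conditions at infinity, the only analytic
potentials left out are those whose heat capacity is harmonic at every
temperature.

\vspace{.2cm}

Chaos at low friction has long been observed numerically, for the Kramers
oscillator \cite{SH} and for particles with randomly reset velocities
\cite{FH}. At high friction the exponent is negative if the potential is
strongly convex with bounded Hessian \cite{DR}. The rigorous results at low
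friction use explicit knowledge of the frictionless motion. Baxendale and
Goukasian \cite{BG} studied small random perturbations of planar Hamiltonian
systems, and Baxendale \cite{Bax} recently proved instability of the Langevin
equation in the one-dimensional well $aq^2+bq^4$ with $a,b>0$. Integrable systems
with several degrees of freedom were discussed heuristically in \cite{LK}.

\vspace{.2cm}

A method which needs less information is due to Bedrossian, Blumenthal and
Punshon-Smith \cite{BBP}. It relates the exponent to a Fisher information and
proves chaos for the Lorenz 96 model and, with computer assistance, for Galerkin
truncations of the two-dimensional Navier-Stokes equations \cite{BP}. It has two
inputs: H\"ormander's condition for the process of tangent directions, and a
shear which comes from the homogeneity of a quadratic drift. In the outlook of
\cite{BBP}, weakly dissipative many-particle systems are named as a class for
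which the available ways of checking the first input are likely inadequate. The
second input is missing as well, since a general potential has no scaling
symmetry. This is the class treated here. We know of no earlier positivity
result for non-integrable Langevin dynamics at low friction.

\vspace{.2cm}

There is a parallel with the analysis of band edges of random Jacobi matrices by
Sadel and Schulz-Baldes \cite{SS} (see also \cite{DG,PW}). Inside a band, the
Pr\"ufer phases have a non-degenerate limit distribution and the Lyapunov
exponent is of the order of the variance of the noise. At a band edge the
transfer matrix is a Jordan block, the distribution collapses, and the exponent
is much larger. Similarly, in our setting an exponent of the order of
the friction produces a non-degenerate distribution of Pr\"ufer variables, and
this is shown to be impossible for anharmonic forces.

\vspace{.2cm}

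We now fix the setting. Let $\Lambda\subset\RR^n$ be a discrete subgroup,
possibly trivial, let $Q\subset\RR^n/\Lambda$ be open and connected, and let
$V:Q\to\RR$ be real analytic with Hessian $V''$. Let $\Pi$ be the projection onto
the coordinates in a set $I\subset\{1,\ldots,n\}$. For friction $\gamma>0$ and
inverse temperature $\beta>0$, consider on $M=Q\times\RR^n$ the equation
\begin{equation}
\label{eq-langevin}
\dd q\;=\;p\,\dd t\;,
\qquad
\dd p\;=\;-\nabla V(q)\,\dd t\,-\,\gamma\,\Pi p\,\dd t\,+\,
\sqrt{2\gamma/\beta}\;\Pi\,\dd W
\;,
\end{equation}
where $W$ is a standard Brownian motion in $\RR^n$. We write $x=(q,p)$,
$H=\frac12|p|^2+V$ and $V_0=\min V$. The hypotheses are:

\vspace{.2cm}

\noindent (V1) The sublevel sets of $V$ are compact and
$\int_Q(1+\|V''\|)\,e^{-\beta V}\dd q<\infty$.

\vspace{.1cm}

\noindent (V2) There is no vector $e\neq0$ for which $\partial_eV$ vanishes
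identically.

\vspace{.1cm}

\noindent (V3) The function $E\in(0,\infty)\mapsto{\rm vol}\{V\leq V_0+E\}$ is
not a multiple of $E^{n/2}$.

\vspace{.2cm}

\noindent Under (V1) the solutions are global and the Gibbs density
$\rho=Z^{-1}e^{-\beta H}$ is stationary. If $J_t$ denotes the derivative of $x_t$
w.r.t. $x_0$ and $x_0$ has density $\rho$, the top Lyapunov exponent is
$$
\lambda(\gamma)\;=\;\lim_{t\to\infty}\,\frac1t\;\EE\,\log\|J_t\|\;.
$$
In the situations below the process is hypoelliptic and $\rho$ is ergodic, so the
limit also holds almost surely without the expectation.

\begin{theo}
\label{theo-main}
Let $\Pi={\bf 1}$ and suppose {\rm (V1)}, {\rm (V2)} and {\rm (V3)}. Then
\begin{equation}
\label{eq-main}
\lim_{\gamma\downarrow0}\;\frac{\lambda(\gamma)}{\gamma}\;=\;+\infty\;.
\end{equation}
In particular, $\lambda(\gamma)>0$ for all sufficiently small $\gamma$.
\end{theo}

In a Fermi-Pasta-Ulam-Tsingou chain it suffices to couple one end to the bath.

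\begin{theo}
\label{theo-chain}
Let $Q=\RR^n$ and $V(q)=\sum_{j=0}^nU(q_{j+1}-q_j)$ with $q_0=q_{n+1}=0$, where
$U$ is a polynomial of degree at least $4$ with $U''>0$. If $1\in I$, then
{\rm \eqref{eq-main}} holds for every $n$ and every $\beta$.
\end{theo}

Hypothesis (V2) is a normalization for $\Pi={\bf 1}$. The directions in which $V$
is constant generate a torus of translations and the motion along them decouples.
The other coordinates solve \eqref{eq-langevin} on the quotient, whose exponent is
a lower bound for the original one. Hypothesis (V3) fails exactly when the heat
capacity equals $n$ at all temperatures. For a single well with $n=1$ this means
that the well is isochronous. It cannot be dropped, because a harmonic potential
has $\lambda(\gamma)=-\gamma/2$ for small $\gamma$. It holds in the following two
cases.

\vspace{.2cm}

\noindent (i) $Q=\RR^n$ and $V(q)/|q|^2\to\infty$ at infinity. This covers the
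Kramers double well, $\phi^4$ lattices, and the Fermi-Pasta-Ulam-Tsingou and Toda
chains with fixed ends.

\vspace{.1cm}

\noindent (ii) $Q$ has finite volume. Thus \eqref{eq-main} holds for every
non-constant analytic potential on a torus, and for any number $N\geq2$ of
particles in a three-dimensional periodic box with the periodized Lennard-Jones
interaction.

\vspace{.2cm}

The proof uses compactness and gives neither a rate in \eqref{eq-main} nor a
threshold for $\gamma$. The band edge scaling suggests
$\lambda(\gamma)\geq c\,\gamma^{1/3}$, but this is not proved here.

\vspace{.2cm}

Section~\ref{sec-linear} explains the relation to band edges.
Section~\ref{sec-FP} shows that, if \eqref{eq-main} fails, the stationary
distributions of the Pr\"ufer variables have a limit with finite Fisher
information. The identity used there and the scheme of arguing by contradiction
are taken from \cite{BBP}. Sections~\ref{sec-regular} and \ref{sec-proper} show
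that the limit is regular and charges no subspace. The main step is
Section~\ref{sec-birkhoff}, which deduces that almost all Hamiltonian orbits have
the same mean Lagrangian. This contradicts (V3), as is checked in
Section~\ref{sec-end}. The algebraic facts about $V$ are proved in the appendix.

\section{The linearization as a band edge problem}
\label{sec-linear}

The matrix $J_t$ solves
$$
\dot J_t\;=\;D_\gamma(q_t)\,J_t\;,
\qquad
D_\gamma(q)\;=\;
\begin{pmatrix}0&{\bf 1}\\-V''(q)&-\gamma\,\Pi\end{pmatrix}\;.
$$
Let $\varphi_t$ be the Hamiltonian flow of $H$. It is complete and analytic, it
preserves Lebesgue measure, and $D\varphi_t$ solves this equation with $\gamma=0$.

\vspace{.2cm}

The following picture is only a motivation. For $\Pi={\bf 1}$, the position part
$\xi$ of a solution gives a solution $\psi=e^{\gamma t/2}\xi$ of the random
Schr\"odinger equation $-\ddot\psi-V''(q_t)\psi=-\frac14\gamma^2\psi$. For $n=1$
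and $\gamma=0$ the potential is periodic and $\dot q_t$ is a periodic solution, so
$0$ is a band edge. The transfer matrix is a Jordan block precisely when the
period has a non-zero derivative w.r.t. the energy. The noise has strength
$g=\sqrt\gamma$, and the law $g^{2/3}$ of \cite{SS} becomes $\gamma^{1/3}$, which
dominates the damping.

\vspace{.2cm}

For $n>1$ there is no periodic background and no explicit Jordan block. We use
instead the Lagrangian $L=\frac12|p|^2-V$ and its Birkhoff sums
$$
A_t(x)\;=\;\int_0^tL(\varphi_sx)\,\dd s\;,
\qquad
\ell(x)\;=\;\lim_{t\to\infty}\frac{A_t(x)}{t}\;.
$$
The limit exists almost everywhere by the ergodic theorem on the compact invariant
sets $\{H\leq E\}$, and it is locally bounded. If $\varphi_tx=(q_t,p_t)$,
Hamilton's principle gives
\begin{equation}
\label{eq-hamilton}
\partial_{p_k}A_t\;=\;p_t\cdot\partial_{p_k}q_t\;.
\end{equation}
Hence $D\varphi_t$ grows at least linearly somewhere if $\ell$ is not constant. A
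similar use of action differences appears in the work of Polterovich \cite{Pol}.
The difficulty is that $\ell$ is merely measurable, so the growth could take place
on very small sets.

\vspace{.2cm}

All that is needed about $V$ and $\Pi$ besides (V1) and (V3) is collected in the
next lemma. It is proved in the appendix.

\begin{lemma}
\label{lem-structure}
In the situation of either theorem the following holds.

\vspace{.1cm}

\noindent {\rm (i)} $\RR^n$ is an orthogonal sum of subspaces $\Bb$, called
blocks, which are invariant under $\Pi$ and all $V''(q)$. Each block is either
harmonic, meaning that $V''(q)$ equals a fixed positive constant on it, or
anharmonic, meaning that $\Bb\oplus\Bb$ has no non-trivial subspace invariant under
all $D_0(q)$.

\vspace{.1cm}

\noindent {\rm (ii)} The vector fields $(\varphi_t)_*\partial_{p_k}$ with
$t\in\RR$ and $k\in I$ span the tangent space at every point of $M$.

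\vspace{.1cm}

\noindent {\rm (iii)} Let ${\cal F}$ be the unit sphere or a Grassmannian of
$\Bb\oplus\Bb$ and let $\gamma\geq0$. Let $Y_\gamma$ be the vector field on
$M\times{\cal F}$ whose first component is the drift of {\rm \eqref{eq-langevin}}
and whose second component is induced by $D_\gamma(q)$. Then the Lie algebra
generated by $Y_\gamma$ and $\partial_{p_k}$, $k\in I$, contains all
$\partial_{p_j}$ and all $\partial_{q_j}$.
\end{lemma}

The matrices $J_t$ and $D\varphi_t$ preserve each $\Bb\oplus\Bb$. There
$D\varphi_t$ has determinant $1$, and it is bounded uniformly in $t$ if $\Bb$ is
harmonic.

\section{Fokker-Planck equation for the Pr\"ufer variables}
\label{sec-FP}

Fix an anharmonic block $\Bb$. Let $d=2\dim\Bb$ and let $\Sp$ be the unit sphere
of $\Bb\oplus\Bb$. The Pr\"ufer variable $v_t=J_tv/|J_tv|$ satisfies
\begin{equation}
\label{eq-pruefer}
\dot v_t\;=\;D_\gamma(q_t)v_t-h(q_t,v_t)\,v_t\;,
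\qquad
\log|J_tv|\;=\;\int_0^th(q_s,v_s)\,\dd s\;,
\end{equation}
where $h(q,v)=v\cdot D_\gamma(q)v$. On $M\times\Sp$ one has
\begin{equation}
\label{eq-div}
\dv Y_\gamma\;=\;-\gamma\,|I|-\gamma\,{\rm Tr}(\Pi|_\Bb)-d\,h
\;\geq\;-2n\gamma-d\,h\;.
\end{equation}
We add a small diffusion on the sphere and consider
$$
\Ll\;=\;Y_\gamma\,+\,\frac\gamma\beta\sum_{k\in I}\partial_{p_k}^2
\,+\,\delta\,\Delta_\Sp\;,
\qquad\delta>0\;.
$$
This does not affect the motion of $x_t$. The next result is a version of the
Fisher information identity of \cite{BBP}. Thanks to the extra diffusion, it
requires no bracket condition on the sphere.

\begin{proposi}
\label{prop-fisher}
For every $\gamma>0$ there are $\delta\in(0,\gamma]$ and a smooth probability
density $f$ on $M\times\Sp$ with marginal $\rho$ such that $\Ll^*f=0$ and
\begin{equation}
\label{eq-fisher}
\sum_{k\in I}\int\frac{|\partial_{p_k}f|^2}{f}
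\;\leq\;\beta\,\Bigl(2n+d+d\;\frac{\lambda(\gamma)}{\gamma}\Bigr)\;.
\end{equation}
\end{proposi}

\noindent {\bf Proof.} Let $\delta>0$. Start the process generated by $\Ll$ from
$\rho$ times the uniform measure. A limit point of the time averages of its law is
stationary and has marginal $\rho$. By Lemma~\ref{lem-structure}(iii) and
H\"ormander's theorem \cite{Hor}, it has a smooth density $f$.

Let $\psi$ be continuous with compact support in $(0,\infty)$ and values in
$[0,1]$. Define $\Phi$ by $\Phi''(s)=\psi(s)/s$ and $\Phi(0)=\Phi'(0)=0$. Then
$0\leq\Phi(s)\leq C_\psi s$ and $s\Phi'(s)-\Phi(s)=\int_0^s\psi\in[0,s]$. From
$\Ll^*f=0$ one gets
$$
\Ll^*\Phi(f)\;=\;\frac{\psi(f)}{f}\,\Gamma\,+\,\Bigl(\int_0^f\psi\Bigr)\,\dv Y_\gamma\;,
\qquad
\Gamma\;=\;\frac\gamma\beta\sum_{k\in I}|\partial_{p_k}f|^2+\delta\,|\nabla_\Sp f|^2\;.
$$
Integrate against $\chi(H/R)$, where $\chi$ is smooth, takes values in $[0,1]$,
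equals $1$ on $(-\infty,1]$ and vanishes on $[2,\infty)$. The functions
$\Ll\chi(H/R)$ are bounded uniformly in $R\geq1$ and vanish on $\{H\leq R\}$. So
the left side tends to $0$ as $R\to\infty$. By (V1), $f\,\dv Y_\gamma$ is
integrable. Letting $R\to\infty$ and then $\psi\uparrow1$, we obtain with
\eqref{eq-div}
\begin{equation}
\label{eq-identity}
\int\frac{\Gamma}{f}\;=\;-\int f\,\dv Y_\gamma\;\leq\;2n\gamma+d\int hf\;.
\end{equation}

It remains to choose $\delta$. Fix $t$ with
$t^{-1}\EE\log\|J_t\|\leq\lambda(\gamma)+\gamma/2$. Let $(x_s,v^\delta_s)$ be the
stationary process, and let $v_s$ solve \eqref{eq-pruefer} along the same path
$x_s$ with $v_0=v_0^\delta$. The law of this path does not depend on $\delta$. By
Gronwall's inequality, $\sup_{s\leq t}|v^\delta_s-v_s|\to0$ in probability as
$\delta\to0$. As $|h|\leq\|D_\gamma(q)\|$ and the latter is $\rho$-integrable,
$$
\int hf\;=\;\frac1t\,\EE\int_0^th(q_s,v_s^\delta)\,\dd s
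\;=\;\frac1t\,\EE\log|J_tv_0|+o(1)
\;\leq\;\lambda(\gamma)+\gamma
$$
for small $\delta$. Together with \eqref{eq-identity} this gives
\eqref{eq-fisher}. \hfill $\Box$

\vspace{.2cm}

From now on we suppose that \eqref{eq-main} fails, namely that
\begin{equation}
\label{eq-contra}
\liminf_{\gamma\downarrow0}\;\lambda(\gamma)/\gamma\;<\;\infty\;.
\end{equation}
An invertible matrix $T$ acts on $\Sp$ by $v\mapsto Tv/|Tv|$. The image of a
measure $\nu$ is denoted by $T\nu$.

\begin{proposi}
\label{prop-limit}
There is a probability measure $\mu=\rho(x)\,\dd x\,\nu_x(\dd v)$ on $M\times\Sp$
with the following properties.

\vspace{.1cm}

\noindent {\rm (a)} For every $t$, one has
$\nu_{\varphi_tx}=D\varphi_t(x)\,\nu_x$ for almost all $x$.

\vspace{.1cm}

\noindent {\rm (b)} For $k\in I$ there is $s_k\in L^2(\mu)$ with
$\partial_{p_k}\mu=s_k\,\mu$ in the sense of distributions.
\end{proposi}

\noindent {\bf Proof.} Take $\gamma\to0$ along a sequence on which
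$\lambda(\gamma)/\gamma$ is bounded above. The densities of
Proposition~\ref{prop-fisher} all have marginal $\rho$, so they have a weak limit
point $\mu$ with the same marginal. For $g\in C_c^\infty(M\times\Sp)$, the
equation $\int f\,\Ll g=0$ gives $\int Y_0g\,\dd\mu=0$ in the limit. As $Y_0$ is
complete, $\mu$ is invariant under its flow, which is (a). By \eqref{eq-fisher}
and the Cauchy-Schwarz inequality,
$|\int f\,\partial_{p_k}g|\leq C(\int fg^2)^{1/2}$. This passes to the limit, and
the Riesz representation theorem gives (b). \hfill $\Box$

\section{Regularity of the limit distribution}
\label{sec-regular}

Along the lines on which the noise acts, $\nu_x$ is continuous in a strong sense.
For $k\in I$ write $x=(x',p_k)$, and let $\bar\nu_{x'}$ be the average of $\nu_x$
over the Maxwell distribution of $p_k$.

\begin{lemma}
\label{lem-lines}
For almost every $x'$, the map $p_k\mapsto\nu_{(x',p_k)}$ agrees almost everywhere
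with a map which is continuous in total variation and whose values are absolutely
continuous w.r.t. $\bar\nu_{x'}$.
\end{lemma}

\noindent {\bf Proof.} By (b), $\partial_{p_k}\mu$ is a finite signed measure.
Hence $\mu$ is the limit in total variation of its mollifications in $p_k$. Each of
them is bounded by a multiple of $\dd p_k\otimes\bar\mu$, where $\bar\mu$ is the
marginal of $(x',v)$. Therefore $\mu=F\,\dd p_k\otimes\bar\mu$, and
$\partial_{p_k}F=s_kF$ is integrable. By Fubini's theorem,
$p_k\mapsto F(x',p_k,\cdot)$ lies in $W^{1,1}(\RR;L^1(\bar\nu_{x'}))$ for almost
every $x'$, and so it has a continuous representative. Finally, $\nu_x$ equals
$F\,\bar\nu_{x'}$ divided by the Maxwell density. \hfill $\Box$

\vspace{.2cm}

The flow transports a weaker form of this regularity to all directions.

\begin{lemma}
\label{lem-sobolev}
There is $G\in L^2_{\rm loc}(M)$ such that, for every $g\in C^1(\Sp)$, the function
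$m_g(x)=\int g\,\dd\nu_x$ lies in $H^1_{\rm loc}(M)$ and satisfies
$|\nabla m_g|\leq\|g\|_{C^1}\,G$.
\end{lemma}

\noindent {\bf Proof.} For $k\in I$ and $\tilde g\in C^1(M\times\Sp)$, property (b)
gives
$$
\partial_{p_k}\Bigl(\rho\int\tilde g\,\dd\nu_x\Bigr)
\;=\;\rho\int\bigl(\partial_{p_k}\tilde g+s_k\,\tilde g\bigr)\,\dd\nu_x\;,
$$
and $x\mapsto\int|s_k|\,\dd\nu_x$ is in $L^2_{\rm loc}$. Choose
$\tilde g(x,v)=g(D\varphi_t(x)v/|D\varphi_t(x)v|)$. Then
$\int\tilde g\,\dd\nu_x=m_g(\varphi_tx)$ by (a). Thus the derivative of $m_g$ along
$(\varphi_t)_*\partial_{p_k}$ is bounded by $\|g\|_{C^1}$ times a function in
$L^2_{\rm loc}$ which does not depend on $g$. By Lemma~\ref{lem-structure}(ii),
finitely many of these vector fields form a frame near any given point.
\hfill $\Box$

\section{Non-degeneracy of the limit distribution}
\label{sec-proper}

Call a measure on $\Sp$ proper if it gives no mass to any subspace of dimension
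less than $d$. Passing to charged subspaces of minimal dimension, as in the next
proof, is an idea of Furstenberg \cite{Fur}. So is Lemma~\ref{lem-bounded} below.

\vspace{.2cm}

We use the following consequence of the orbit theorem \cite{Sus}. Consider finitely
many complete vector fields whose Lie algebra spans a space of dimension $N_0$ at a
point $z$. Let $F_N(\tau)$ be obtained from $z$ by applying their flows in cyclic
order for times $\tau_1,\ldots,\tau_N$. Then, for every large $N$, the map $F_N$
has rank at least $N_0$ at some $\tau\in\RR^N$. If the fields are analytic, this
then holds for almost all $\tau$.

\begin{proposi}
\label{prop-proper}
The measure $\nu_x$ is proper for almost every $x$.
\end{proposi}

\noindent {\bf Proof.} Otherwise let $j<d$ be minimal such that $\nu_x$ charges a
$j$-dimensional subspace for a set of $x$ of positive measure. Let $M_0$ be a Borel
set of full measure on which no smaller subspace is charged. Let ${\cal F}$ be the
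Grassmannian of $j$-dimensional subspaces and
$$
\Gg\;=\;\{(x,w)\in M_0\times{\cal F}\;:\;\nu_x(w)>0\}\;.
$$
Distinct $j$-dimensional subspaces intersect in a $\nu_x$-null set, so $\Gg$ has
countable fibres over $M$. Draw $x$ from $\rho$ and then $j$ independent points
from $\nu_x$. They almost surely span some $w\in{\cal F}$. Let $\theta$ be the law
of $(x,w)$ conditioned on $\Gg$, so that
$$
\theta\;=\;{\rm const}\cdot\rho(x)\,\dd x\,\sum_w\nu_x(w)^j\,\delta_w\;.
$$
By (a), $\theta$ is invariant under the flow of $Y_0$ on $M\times{\cal F}$.

Let $k\in I$. For almost every $x'$, the measure $\bar\nu_{x'}$ charges no subspace
of dimension less than $j$, and hence only countably many of dimension $j$. By
Lemma~\ref{lem-lines}, $w$ is $\theta$-almost surely one of them. It follows that,
under $\theta$, the conditional law of $p_k$ given $(x',w)$ has a density.

Define a Markov chain $z_0,z_1,\ldots$, with $z_0$ distributed as $\theta$, by
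repeating the following cycle of steps. First apply the flow of $Y_0$ for an
independent Gaussian time. Then, for each $k\in I$ in turn, resample $p_k$ from its
conditional law. Every step preserves $\theta$, so $z_N\in\Gg$ almost surely.
Moreover $z_N=F_N(\tau)$, where $F_N$ is built from $z_0$ and the fields $Y_0$ and
$\partial_{p_k}$, $k\in I$. Each $\tau_i$ has a conditional density given the past.
Therefore there is a point $z_0=((q_0,p_0),w_0)$ for which $F_N^{-1}(\Gg)$ has
positive Lebesgue measure for all $N$.

By Lemma~\ref{lem-structure}(iii), the Lie algebra of these fields contains all
$\partial_{p_i}$ and $\partial_{q_i}$. Suppose that its dimension at $z_0$ exceeds
$2n$. Apply the orbit theorem on $M\times{\cal F}$ and on $M$. For large $N$ and
almost every $\tau$, the map $F_N$ then has rank larger than $2n$ and its
projection to $M$ has rank $2n$. Near such a $\tau$, the point $x$ and one
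coordinate $y$ of $w$ can be completed to a coordinate system on $\RR^N$. The set
$F_N^{-1}(\Gg)$ meets each coordinate line in the direction $y$ in a countable set.
It is therefore a null set, which is a contradiction.

Hence no element of the Lie algebra has a component along ${\cal F}$ at $z_0$. For
the iterated brackets of $Y_0$ with the $\partial_{q_i}$, this says that all
Taylor coefficients of $D_0$ at $q_0$ preserve $w_0$. As $V$ is analytic and $Q$ is
connected, every $D_0(q)$ preserves $w_0$. This is impossible on an anharmonic
block. \hfill $\Box$

\vspace{.2cm}

Fix a smooth $\zeta:\RR\to[0,1]$ which equals $1$ on $[-1,1]$ and vanishes outside
$[-2,2]$. For $\eta>0$ and a probability measure $\nu$ on $\Sp$, set
$$
K_\eta(\nu)\;=\;\sup_{a\in\Sp}\;\int\zeta(a\cdot v/\eta)\,\nu(\dd v)\;.
$$
If $\nu$ is proper, then $K_\eta(\nu)\to0$ as $\eta\to0$, by compactness of $\Sp$.

\begin{lemma}
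\label{lem-bounded}
If $\det T=1$, $K_\eta(\nu)<\frac12$ and $K_\eta(T\nu)<\frac12$, then
$\|T\|\leq\eta^{-2}$.
\end{lemma}

\noindent {\bf Proof.} By the singular value decomposition there are $a,a'\in\Sp$
with $|Tv|\geq\|T\|\,|a\cdot v|$ and $|a'\cdot Tv|\leq1$ for all $v\in\Sp$. By
hypothesis, some $v$ satisfies both $|a\cdot v|>\eta$ and $|a'\cdot Tv|>\eta\,|Tv|$.
Hence $1\geq\eta^2\|T\|$. \hfill $\Box$

\section{Birkhoff sums of the Lagrangian}
\label{sec-birkhoff}

Nothing is known about $D\varphi_t$ at the times when the orbit visits points where
$\nu_x$ is nearly degenerate. We therefore use \eqref{eq-hamilton} only at the times
of return to a good set. The point is to show that these returns are frequent enough
at {\it every} point of almost every line, so that $\ell$ has no place to jump.

\begin{proposi}
\label{prop-constant}
Under {\rm \eqref{eq-contra}}, the function $\ell$ is almost everywhere constant.
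\end{proposi}

\noindent {\bf Proof.} {\it Step 1: good sets.} Let $\nu^\Bb_x$ be the measures
constructed above for the anharmonic block $\Bb$. For $R,\eta^{-1}\in\NN$ and $\chi$
as in Section~\ref{sec-FP}, set
$$
u(x)\;=\;\chi(H(x)/R)\,\prod_{\Bb\ {\rm anharmonic}}
\Bigl(\tfrac12-K_\eta(\nu^\Bb_x)\Bigr)_+\;.
$$
The supremum defining $K_\eta$ may be taken over a countable set. By
Lemma~\ref{lem-sobolev}, it is a supremum of functions whose gradients have a common
bound in $L^2_{\rm loc}$. Hence $u\in H^1(M)$. Also $0\leq u\leq1$, and $u$ is
supported in the compact invariant set $M_R=\{H\leq2R\}$.

Fix $k\in I$, write $\partial=\partial_{p_k}$, and set $u_t=u\cdot(u\circ\varphi_t)$.
Below, constants may depend on $u$, but not on $t$. Property (a),
Lemma~\ref{lem-bounded} and \eqref{eq-hamilton} give
\begin{equation}
\label{eq-good}
\|D\varphi_t\|\;\leq\;C\;,
\qquad
|\partial A_t|\;\leq\;C
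\qquad\mbox{almost everywhere on }\{u_t>0\}\;.
\end{equation}
As $\nabla u=0$ almost everywhere on $\{u=0\}$, the chain rule and \eqref{eq-good}
imply $|\partial u_t|\leq|\nabla u|+C\,|\nabla u|\circ\varphi_t$. Since $\varphi_t$
preserves volume,
\begin{equation}
\label{eq-uniform}
\sup_t\;\|\partial u_t\|_{L^2}\;<\;\infty\;.
\end{equation}

\vspace{.1cm}

\noindent {\it Step 2: averaging.} Define
$$
m_T\;=\;\frac1T\int_T^{2T}u_t^2\,\dd t\;,
\qquad
\tilde m_T\;=\;\frac1T\int_T^{2T}u_t^2\;\frac{A_t}{t}\,\dd t\;.
$$
Let $b$ be the conditional expectation of $u^2$ w.r.t. the invariant sets, for
Lebesgue measure on $M_R$, and let $m=u^2b$. By the ergodic theorem, $m_T\to m$ and
$\tilde m_T\to\ell\,m$ boundedly and almost everywhere. The Cauchy-Schwarz inequality
gives
$$
|\partial\sqrt{m_T}|^2\;\leq\;\frac1T\int_T^{2T}|\partial u_t|^2\,\dd t\;.
$$
Thus \eqref{eq-uniform} shows that
\begin{equation}
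\label{eq-root}
\partial\sqrt m\;\in\;L^2\;,
\end{equation}
and that $\partial m_T\to\partial m$ weakly in $L^2$. Next,
$$
\partial\tilde m_T-\ell\,\partial m_T
\;=\;
\frac1T\int_T^{2T}
\Bigl[\,2\,u_t\,\partial u_t\,\Bigl(\frac{A_t}{t}-\ell\Bigr)
+u_t^2\;\frac{\partial A_t}{t}\,\Bigr]\dd t\;.
$$
The first term tends to $0$ in $L^1$, by \eqref{eq-uniform} and because
$A_t/t\to\ell$ in $L^2(M_R)$. The second is bounded by $C/T$ due to \eqref{eq-good}.
Hence, in the sense of distributions,
\begin{equation}
\label{eq-product}
\partial(\ell\,m)\;=\;\ell\,\partial m\;.
\end{equation}

\vspace{.1cm}

\noindent {\it Step 3: recurrence.} As $b$ is invariant, for every $\epsilon>0$
$$
\int_{M_R}\frac{u^2}{b+\epsilon}\,\dd x\;=\;\int_{M_R}\frac{b}{b+\epsilon}\,\dd x
\;\leq\;{\rm vol}(M_R)\;.
$$
Letting $\epsilon\to0$ gives a form of Kac's lemma:
\begin{equation}
\label{eq-kac}
\int_{\{u>0\}}\frac{u^4}{m}\;\dd x\;<\;\infty\;.
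\end{equation}
Now restrict to a line in the direction $p_k$, parametrized by $s$. On almost every
such line, $u$, $\sqrt m$ and $\ell m$ have representatives in $H^1(\RR)$, the
identity \eqref{eq-product} holds, and the integral corresponding to \eqref{eq-kac}
is finite. Let $s_0$ be any point with $u(s_0)>0$. If $m(s_0)=0$, then
\eqref{eq-root} would give
$$
m(s)\;\leq\;|s-s_0|\;\|\partial\sqrt m\|^2_{L^2(\RR)}\;,
$$
and $u^4/m$ would not be integrable near $s_0$. Therefore $m>0$ near $s_0$. There
$\ell=(\ell m)/m$ is absolutely continuous, and its derivative vanishes by
\eqref{eq-product}. So $\ell$ is almost everywhere constant on a neighborhood of
$s_0$ in the line.

\vspace{.1cm}

\noindent {\it Step 4: covering.} There are only countably many functions $u$, so on
almost every line Step 3 applies to all of them. On almost every line, moreover, each
$\nu^\Bb_x$ has a representative which is continuous in total variation
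(Lemma~\ref{lem-lines}) and which is proper at almost every point
(Proposition~\ref{prop-proper}). The mass of any fixed subspace is then continuous
and vanishes almost everywhere, so the representative is proper at every point. It
also yields the continuous representative of each $u$. Thus every point of the line
has $u>0$ for large $R$ and small $\eta$, and $\ell$ is almost everywhere constant on
the whole line.

We have shown that $\partial_{p_k}\ell=0$ in the sense of distributions for all
$k\in I$. Because $\ell\circ\varphi_t=\ell$, the derivatives of $\ell$ along all
$(\varphi_t)_*\partial_{p_k}$ vanish as well. By Lemma~\ref{lem-structure}(ii),
$\nabla\ell=0$, and $M$ is connected. \hfill $\Box$

\section{Application to the low friction limit}
\label{sec-end}

We now prove Theorems~\ref{theo-main} and \ref{theo-chain}. The potential in
Theorem~\ref{theo-chain} is a polynomial with $V(q)/|q|^2\to\infty$, so (V1) and (V3)
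hold in both cases. Suppose that \eqref{eq-main} fails. Then $\ell$ equals a constant
$c$ by Proposition~\ref{prop-constant}. Set
$$
\Omega(E)\;=\;\int_M(E-H)_+\,\dd x\;,
\qquad\mbox{so that}\qquad
\Omega'(E)\;=\;{\rm vol}\{H<E\}\;.
$$
The set $\{H<E\}$ is invariant, and hence $\int_{H<E}L\,\dd x=c\,\Omega'(E)$. On the
other hand $L=|p|^2-H$, and
$$
\int_{H<E}|p|^2\,\dd x\;=\;n\,\Omega(E)\;,
\qquad
\int_{H<E}H\,\dd x\;=\;E\,\Omega'(E)-\Omega(E)\;,
$$
the first identity by an integration by parts in $p$. Consequently
$$
(n+1)\,\Omega(E)\;=\;(E+c)\,\Omega'(E)\;.
$$
As $\Omega>0$ on $(V_0,\infty)$ and $\Omega(V_0)=0$, it follows that $c=-V_0$ and
$\Omega(E)=C\,(E-V_0)^{n+1}$. This is the Duistermaat-Heckman formula \cite{DH} of a
harmonic oscillator. Taking the Laplace transform and carrying out the Gaussian
integral over $p$, one finds
$$
\int_Qe^{-s(V-V_0)}\,\dd q\;=\;C'\,s^{-n/2}
\qquad\mbox{for all }s>0\;.
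$$
By uniqueness of the Laplace transform, ${\rm vol}\{V\leq V_0+E\}$ is a multiple of
$E^{n/2}$. This contradicts (V3) and proves both theorems. \hfill $\Box$

\section*{Appendix: Structure of the linearized equation}

Here Lemma~\ref{lem-structure} is proved. We first note a general fact. Let $\Bb$ be a
minimal non-zero subspace invariant under all $V''(q)$, and suppose that $V''|_\Bb$ is
not constant. Then $\Bb$ is anharmonic. Indeed, let $w\neq0$ be a subspace of
$\Bb\oplus\Bb$ invariant under all $D_0(q)$. It is invariant under
$D_0(q)^2=-V''(q)\oplus V''(q)$. By minimality, $w\cap(0\oplus\Bb)$ is either
$0\oplus\Bb$ or $0$. In the first case, applying $D_0(q)$ shows that
$w=\Bb\oplus\Bb$. In the second case, minimality shows that $w$ is the graph of a
linear map $C$ defined on all of $\Bb$. Invariance of this graph means
$V''(q)|_\Bb=-C^2$ for all $q$, which was excluded.

\vspace{.2cm}

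Consider the situation of Theorem~\ref{theo-main}. The matrices $V''(q)$ are
symmetric, so $\RR^n$ is an orthogonal sum of minimal invariant subspaces. If $V''$ is
constant on one of them, that subspace is spanned by a vector $e$ with
$V''(q)e=\kappa e$. Suppose $\kappa\leq0$. Then $V$ is concave on every maximal
segment in $Q$ with direction $e$. By (V1), $V$ would tend to $+\infty$ at a finite
endpoint, so there is none. A concave function on $\RR$ which is bounded below is
constant, and this contradicts (V2). Hence $\kappa>0$, which proves (i).

For (ii), consider a tangent vector which is symplectically orthogonal to all the
fields in question. It generates a solution of $\ddot\xi=-V''(q_t)\xi$ with
$\Pi\xi(t)=0$ for all $t$. As $\Pi={\bf 1}$, the vector vanishes. Item (iii) follows
from
\begin{equation}
\label{eq-bracket}
[\partial_{p_j},Y_\gamma]\;=\;\partial_{q_j}-\gamma\,\Pi_{jj}\,\partial_{p_j}\;.
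\end{equation}

\vspace{.2cm}

Now consider the chain of Theorem~\ref{theo-chain} and let $N\geq4$ be the degree of
$U$. Write $q_{j+1}-q_j=a_j\cdot q$, so that
$V''(q)=\sum_{j=0}^nU''(a_j\cdot q)\,a_ja_j^T$. This matrix is not constant. We claim
that $\RR^n$ is a minimal invariant subspace, which gives (i) with a single block. This
is trivial for $n=1$. For $n\geq2$, a subspace invariant under all $V''(q)$ is also
invariant under their derivatives. For $1\leq j<n$, the derivative
$\partial_{q_j}^{N-3}\partial_{q_{j+1}}V''$ is a non-zero multiple of $a_ja_j^T$. The
derivatives $\partial_{q_1}^{N-2}V''$ and $\partial_{q_n}^{N-2}V''$ then also provide
$a_0a_0^T$ and $a_na_n^T$. The $a_j$ span $\RR^n$ and $a_j\cdot a_{j+1}\neq0$.
Therefore a non-zero invariant subspace contains one of the $a_j$, and then all of
them.

For (ii), argue as above to get a solution $\xi$ with $\xi_1=0$ for all $t$. The matrix
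$V''$ is tridiagonal and its off-diagonal entries $-U''$ never vanish. So
$\xi_2,\ldots,\xi_n$ vanish in turn.

For (iii), suppose that the Lie algebra contains
$\partial_{p_1},\ldots,\partial_{p_j}$, as it does for $j=1$. It contains
$\partial_{q_j}$ by \eqref{eq-bracket}. The $(N-1)$-fold bracket of $\partial_{q_j}$
with $Y_\gamma$ has no component along ${\cal F}$, because $V''$ has degree $N-2$. It
equals the constant field $-\nabla(\partial_{q_j}^{N-1}V)\cdot\partial_p$. For $j<n$
this is a combination of $\partial_{p_1},\ldots,\partial_{p_{j+1}}$ in which the last
coefficient is non-zero. Induction on $j$ completes the proof. \hfill $\Box$

\end{document}
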